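# Exponential Lower Bounds for the Optimal LLL Algorithm, Deep Insertions and BKZ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove exponential lower bounds for three classical lattice reduction algorithms whose worst-case complexity has been open. The LLL algorithm with parameter $\delta=1$ needs $2^{\Omega(n)}$ swaps on a family of $n$-dimensional integer bases of polynomial size, in whatever order the swaps are made. Moreover, there is an absolute constant $\delta_0<1$ such that, for all $\delta\in[\delta_0,1]$, LLL with deep insertions needs $2^{\Omega(n)}$ insertions and BKZ with any block size $\beta\ge10$ needs $2^{\Omega(n/\beta)}$ tours.

## 1. Introduction

This paper concerns the worst-case running time of lattice basis reduction, a standard tool in integer programming, computer algebra and cryptanalysis. The algorithms that we consider improve a basis step by step until no step of a certain kind applies.

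The LLL algorithm [LLL82] swaps two neighbouring vectors whenever this shrinks a squared Gram–Schmidt norm below $\delta$ times its value. It runs in polynomial time for every fixed $\delta\in(1/4,1)$. The case $\delta=1$, called the *optimal LLL algorithm*, directly generalizes Gauss's algorithm and has the strongest output guarantee. It is polynomial in fixed dimension [Len01, Akh03], but its complexity in growing dimension has remained open.

Schnorr and Euchner [SE94] introduced two stronger algorithms. *LLL with deep insertions* may move a vector over any distance, and *BKZ* repeatedly finds shortest vectors in blocks of size $\beta$. No polynomial bound on the number of steps is known for either, even for fixed $\delta<1$; see [GN08] for experiments. This has led to polynomial variants of deep insertion [FSW14] and to analyses of BKZ stopped after polynomially many tours [HPS11, LN25]. To our knowledge, no superpolynomial lower bound was known for any of the three algorithms.

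Our approach comes from the theory of infinite games. Friedmann [Fri11] showed that strategy improvement is exponential by making it run a binary counter. The profitable move that sets a high bit is kept from the algorithm until the lower bits have finished, and making that move resets them. The scheme has since been applied to policy iteration and pivoting rules [Fea10, FHZ11, ZY26]. Its doubling pattern goes back to Klee and Minty [KM72].

We carry this scheme over to lattices. That LLL resembles a sorting algorithm is folklore. We build bases on which all three algorithms do nothing but sort, with sort keys that depend on the set of preceding vectors. This dependence suffices both to postpone and to reset. The lower bounds are as follows.

| Algorithm | Parameters | Lower bound | Bits per entry |
|---|---|---|---|
| LLL, any swap order | $\delta=1$ | $2^{(n-2)/5}$ swaps | $O(n\log n)$ |
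| Deep insertions | $1-10^{-10}\le\delta\le1$ | $2^{n/4-1}$ insertions | $O(n)$ |
| BKZ | $1-10^{-17}\le\delta\le1$, $\beta\ge10$ | $2^{(n-6)/(\beta-3)-1}$ tours | $O(n)$ |

The last two rows include fixed values $\delta<1$, for which LLL itself is polynomial. The constants are not optimized, and we do not cover the customary value $\delta=0.99$.

Sections 2 and 3 recall lattice bases and the three algorithms. Section 4 introduces key systems and realizes them by integer bases. Sections 5, 6 and 7 contain the lower bounds for the optimal LLL algorithm, deep insertions and BKZ.

## 2. Lattice Bases

A *basis* is a sequence $b_1,\dots,b_n$ of linearly independent vectors in $\mathbb Z^n$. Let $\pi_i$ be the projection orthogonal to $b_1,\dots,b_{i-1}$, and put
$$b_i^*=\pi_i(b_i),\qquad \mu_{k,i}=\langle b_k,b_i^*\rangle/\|b_i^*\|^2 .$$
*Size reduction* subtracts integer multiples of earlier vectors from $b_k$ to achieve $|\mu_{k,i}|\le1/2$ for all $i<k$. If all these coefficients satisfy $|\mu_{k,i}|<1/2$, it changes nothing, and we call the basis *size-reduced*.

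The *insertion* of $b_k$ at position $i<k$ moves $b_k$ directly in front of $b_i$. It is *improving* if
$$\|\pi_i(b_k)\|^2<\delta\,\|b_i^*\|^2 .$$
A *swap* is an insertion with $k=i+1$. An improving insertion decreases $(\|b_1^*\|,\dots,\|b_n^*\|)$ lexicographically, so an algorithm that only makes such insertions terminates.

## 3. Reduction Algorithms

All three algorithms keep the vectors under consideration size-reduced.

The *LLL algorithm* makes improving swaps until there are none. Its standard version always takes the leftmost one.

*LLL with deep insertions* takes the least $k$ such that $b_k$ has an improving insertion, and performs the one with the least $i$. It stops when there is no such $k$.

The *block* of position $i$ consists of the positions $i,\dots,\min(i+\beta-1,n)$. *BKZ* first runs standard LLL and then performs *tours*. A tour executes the following steps for $i=1,\dots,n-1$.

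1. Find a nonzero integer combination $v$ of the vectors in the block of $i$ that minimizes $\|\pi_i(v)\|$.
2. If $\|\pi_i(v)\|^2<\delta\|b_i^*\|^2$, put $v$ in front of $b_i$ and remove the linear dependency. For $v=\pm b_k$, this is the insertion of $b_k$ at $i$.
3. Run standard LLL on the basis, or on an initial part of it that contains the block.

BKZ stops after a tour that leaves the basis unchanged.

## 4. Key Systems

A *key system* consists of a set $X$ of $n$ elements, integer *base values* $d(x)$, and symmetric integer *weights* $w(x,s)$ with $w(x,x)=0$. The *key* of $x$ at a set $S\not\ni x$ is
$$k(x\mid S)=d(x)-\sum_{s\in S}w(x,s).$$
Given an order of $X$, the *prefix* of a position is the set of elements in front of it. Keys at a position are taken at its prefix. For vectors indexed by $X$, we write $\pi_S$ for the projection orthogonal to those indexed by $S$.

**Lemma 4.1.** *Let all weights be nonnegative. Let $\Gamma\ge1$ satisfy $\sum_s\sqrt{w(x,s)}\le\Gamma$ for all $x$, and $|d(x)-d(s)|\le\Gamma^2$ whenever $w(x,s)>0$. Put $\eta=10^{-4}\Gamma^{-6}$ and $D=\max_x|d(x)|$. There are a number $M$ and a basis $(b_x)_{x\in X}$ with entries of $O(\log(n/\eta)+\eta D)$ bits such that:*

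1. *In every order of the basis, $\sum_{k>i}|\mu_{k,i}|<1/40$ for all $i$.*
2. *$\bigl|\ln(\|\pi_Sb_x\|^2/M^2)-\eta\,k(x\mid S)\bigr|\le\eta/5$ for all $x\notin S$.*
3. *$\|\pi_S\sum_{x\notin S}z_xb_x\|^2\ge0.98\sum_{x\notin S}z_x^2\|b_x\|^2$ for all $S$ and all reals $z_x$.*

*Proof.* Put $\varepsilon=2\Gamma\sqrt\eta$, so that $\varepsilon\le1/50$ and $\varepsilon^3=0.08\,\eta$. The symmetric matrix $E^0$ with entries $\sqrt{\eta w(x,s)}$ has row sums at most $\varepsilon/2$. Hence $I+E^0$ is the Gram matrix of $n$ unit vectors in $\mathbb R^n$. Scale the vector of $x$ to length $Me^{\eta d(x)/2}$ and round its coordinates to obtain $b_x$.

Let $\lambda_x=\|b_x\|$, and let $I+E$ be the Gram matrix of the vectors $b_x/\lambda_x$. We choose $M$ such that, for all $x$,
$$\sum_s|E_{xs}|\max\Bigl(\frac{\lambda_x}{\lambda_s},\frac{\lambda_s}{\lambda_x}\Bigr)\le\varepsilon,\qquad
\sum_s|E_{xs}^2-\eta w(x,s)|\le\frac{\eta}{100},\qquad
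\Bigl|\ln\frac{\lambda_x^2}{M^2}-\eta d(x)\Bigr|\le\frac{\eta}{100}.\tag{a}$$
Before rounding, the first expression is at most $(\varepsilon/2)e^{\eta\Gamma^2/2}<0.6\,\varepsilon$ and the other two vanish. Rounding changes each $E_{xs}$ and $\ln\lambda_x$ by $O(\sqrt n\,e^{\eta D/2}/M)$, and all ratios $\lambda_x/\lambda_s$ are $O(e^{\eta D})$. So (a) holds if $M$ is a large constant times $n^2e^{2\eta D}/\eta$. This gives the bound on the entries.

By (a), the spectral norm of $E$ is at most $\varepsilon$. Thus the $b_x$ are independent, and every combination satisfies $\|\sum z_xb_x\|^2\ge(1-\varepsilon)\sum z_x^2\lambda_x^2$. Since $\pi_S$ only subtracts a combination of the vectors in $S$, (3) follows.

Fix $S$ and let $T=X\setminus S$. The Gram matrix of the vectors $\pi_Sb_x/\lambda_x$ for $x\in T$ is
$$C=I+E_{TT}-E_{TS}(I+E_{SS})^{-1}E_{ST}.$$
Write $C_{xx}=1-q$ and $p=\sum_{s\in S}E_{xs}^2\le\varepsilon^2$. Then $p/(1+\varepsilon)\le q\le p/(1-\varepsilon)$, so
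$$|\ln C_{xx}+p|\le|q-p|+q^2\le2\varepsilon^3=0.16\,\eta .$$
Together with (a), this proves (2).

Finally, let $S$ be the prefix of $s$. The coefficient of a later element $x$ on $s$ is $\lambda_xC_{xs}/(\lambda_sC_{ss})$. By (a), the matrix $(\lambda_xE_{xs}/\lambda_s)$ has absolute column sums at most $\varepsilon$. Conjugating the formula for $C$ by $\operatorname{diag}(\lambda)$ gives
$$\sum_{x\in T\setminus\{s\}}|\lambda_xC_{xs}/\lambda_s|\le\varepsilon+\frac{\varepsilon^2}{1-\varepsilon}.$$
Dividing by $C_{ss}\ge1-\varepsilon$ proves (1). ∎

**Corollary 4.2.** *Let $e^{-\eta/2}\le\delta\le1$, and take this basis in any order.*

1. *The basis is size-reduced.*
2. *Inserting $y$ at the position of $x$ is improving if $y$ has a smaller key there than $x$. It is not improving if $y$ has a larger key.*
3. *Step 1 of BKZ returns $\pm b_y$ for some $y$ whose key is least in the block.*

*Proof.* Item (1) is immediate. Distinct keys differ by at least 1, so the logarithms of the squared projected norms differ by at least $3\eta/5$. This gives (2). A combination with two or more nonzero integer coefficients has squared projected norm at least $1.96\min\|b_y\|^2$, with the minimum taken over the block. It is therefore not shortest, which gives (3). ∎

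From now on we identify bases with orders. Our arguments do not depend on how ties between keys are resolved.

## 5. Lower Bound for the Optimal LLL Algorithm

In this section weights may have either sign. Adding a constant to all weights $w(x,s)$ with $x\ne s$ affects no comparison, so they can be made nonnegative at the end.

An element may *pass* its left neighbour if its key at the neighbour's position is at most the neighbour's key. We call such a swap *allowed*. An order is *stable* if no allowed swap has strict inequality. By Corollary 4.2, LLL makes only allowed swaps and ends in a stable order.

A key system with a start order and a distinguished element $f$, the *flag*, is an *$N$-counter* if every sequence of allowed swaps from the start order satisfies the following.

- **(C1)** If it ends with $f$ in the last position, it has length at least $N$.
- **(C2)** If it ends in a stable order, then $f$ is in the last position.

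### 5.1. Doubling Gadget

Let $A$ be an $N$-counter with $m\ge2$ *old* elements, start order $1,\dots,m$, and keys $k_A$ of absolute value at most $K$. We add five elements.

- The *probe* $q$ waits until $A$ has finished.
- The *reset* $r$ then makes the old elements return to their start order.
- The *sweeper* $z$ verifies that they have done so.
- The element $c$ then *cancels* the effect of $r$, so that $A$ runs again.
- The element $g$ brings $z$ back, so that the flag can reach the end.

The new start order is $z,1,\dots,m,q,r,c,g$, and the flag remains $f$.

Put $M_i=(10m^2)^i(K+1)$. Write $[x]$ for the indicator of $x\in S$, and let $\sigma=\sum_{i\in S\cap A}i$. Table 1 defines the keys. The coefficient of $[s]$ in the key of $x$ always equals that of $[x]$ in the key of $s$, so this is a key system.

| Element | Key at $S$ |
|---|---|
| $i\in A$ | $k_A(i\mid S\cap A)+2M_0[z]+2M_0\,i\,([r]-[c])+2M_1\mathbf 1_{i=f}\,([q]-[r])$ |
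| $z$ | $-M_0+2M_0\lvert S\cap A\rvert+4M_0[r]+2M_3[c]-4M_3[g]$ |
| $q$ | $-M_1+2M_1[f]-2M_2[r]$ |
| $r$ | $M_2-2M_2[q]-2M_1[f]+4M_0[z]+2M_0\sigma$ |
| $c$ | $-M_3+2M_3[z]-2M_4[g]-2M_0\sigma$ |
| $g$ | $M_4-2M_4[c]-4M_3[z]$ |

*Table 1. The doubling gadget.*

In each row, the terms involving $k_A$ or $M_0$ contribute less than $M_1$ in absolute value.

**Lemma 5.1.** *Under allowed swaps, $q$ always precedes $r$, and $c$ always precedes $g$.*

*Proof.* When $q$ and $r$ are compared, neither is in the prefix. Their keys are then at most $M_1$ and at least $M_2-3M_1$, respectively. Likewise, the keys of $c$ and $g$ are at most $M_3$ and at least $M_4-4M_3$. ∎

Hence the following holds in all other comparisons.

- The key of $q$ is $M_1$ if $f$ is in the prefix, and $-M_1$ otherwise.
- The key of $r$ is within $3M_1$ of $-M_2$.
- The key of $c$ is within $M_1$ of $M_3$ if $z$ is in the prefix, and within $M_1$ of $-M_3$ otherwise.
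- The key of $g$ is at most $-M_4$.

If the prefix contains $q$ and $r$ but not $c$, the keys of the old elements strictly increase with $i$, because $2M_0>2K$. We call this the *reset context*. If the prefix contains $q$, $r$ and $c$, the old elements compare exactly as in $A$.

### 5.2. Phases

Phase 1 lasts until $q$ first moves, and phase 2 until $c$ first moves. The rest is phase 3.

**Lemma 5.2.** *No order in phase 1 is stable, and completing the phase takes at least $N$ swaps.*

*Proof.* At the front, $z$ has key $-M_0<-K$ and is not passed. None of $r,c,g$ can pass its left neighbour. The probe can pass its left neighbour exactly when this neighbour is $f$, and then the inequality is strict. Old elements compare as in $A$. The claims follow from (C2) and (C1) for $A$. ∎

**Lemma 5.3.** *No order in phase 2 is stable, and the phase can only end in the order $q,r,1,\dots,m,z,c,g$.*

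*Proof.* The probe has passed $f$ and now has key $-M_1$. So neither $z$ nor an old element passes $q$ or $r$. Conversely, $q$ and $r$ have strictly smaller keys than any such left neighbour. The element $c$ can pass only $z$, so $c$ and $g$ stay at the end during this phase.

While $r$ is behind $z$, the key of $z$ is $-M_0$ and no old element passes it. Once $r$ has passed $z$, all old elements are in the reset context. If $p$ of them precede $z$, the key of $z$ is $(2p+3)M_0$, while that of $i$ at the same position is within $K$ of $2iM_0$. So $i$ can pass $z$ exactly when $i\le p+1$, and the comparison is strict.

By induction, the old elements in front of $z$ are $1,\dots,p$ in this order, and $z$ never passes them. This proves the claim about the final order.

A stable order would begin with $q,r$ and have the old elements behind $z$ in increasing order. Then the right neighbour of $z$ would be $p+1$, or $c$ if $p=m$. Either has a strictly smaller key than $z$, a contradiction. ∎

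**Lemma 5.4.** *In phase 3, the order induced on $A$ starts as $1,\dots,m$ and changes only by allowed swaps of $A$. Every stable order of this phase ends with all the old elements, in an order that is stable in $A$.*

*Proof.* The sweeper cannot pass $c$, because neither $c$ nor $g$ is in the prefix of that comparison. So $c$ keeps a key close to $-M_3$, and no old element passes it. Also, $q$ and $r$ stay in front of all old elements.

The old elements in front of $c$ are in increasing order and in the reset context, so they are not swapped with each other. Those behind $c$ compare as in $A$. This proves the first claim.

In a stable order, $c$ precedes all old elements, since its key is smaller than theirs. So does $g$, whose key is also smaller than that of $z$. Behind $c$ and $g$, the key of $z$ is close to $-2M_3$, so $z$ precedes all old elements too. The second claim follows. ∎

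### 5.3. Lower Bound Proof

Before phase 3, the last element is $g$. So the flag reaches the last position only after $N$ swaps in phase 1 and, by Lemma 5.4, another $N$ swaps in phase 3. Every reachable stable order belongs to phase 3 and ends with $f$. Hence the new system is a $2N$-counter. Its keys have absolute value at most $4M_4$.

**Theorem 5.5.** *For every $h\ge0$ there is a basis of dimension $n=5h+2$, with entries of $O(n\log n)$ bits, on which the LLL algorithm with $\delta=1$ makes at least $2^h$ swaps, whatever rule selects them.*

*Proof.* Two elements with $d(1)=1$, $d(2)=0$, weight 0 and flag 1 form a 1-counter. Applying the gadget $h$ times gives a $2^h$-counter whose keys are bounded by some $K=2^{O(n\log n)}$. After adding a constant, its weights lie in $[0,4K]$. Apply Lemma 4.1 with $\Gamma=2nK$, and then Corollary 4.2. ∎

## 6. Lower Bound for Deep Insertions

The gadget of Section 5 needs ever larger weights, which forces $\delta$ towards 1. We now give a counter with bounded weights. Here the postponed moves belong to vectors at the far end of the basis, which the algorithm examines last.

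### 6.1. Construction

Level $j\in\{1,\dots,h\}$ has three *tokens* $t_j^1,t_j^2,t_j^3$ and a *guard* $u_j$. The token $t_j^2$ has sign $-$, and the other two have sign $+$. Table 2 defines the system. Weights not determined by the table and symmetry are zero.

| Element | Base value | Weights |
|---|---|---|
| $t_j^y$ | $-13j$ for $j>1$; $-12-y$ for $j=1$ | to $t_{j+1}^z$: $z-1$ if $y\ne2$, and $3-z$ if $y=2$ |
| $u_j$ | $-13j+1$ | to each $t_j^y$: $4$ |

*Table 2. The system for deep insertions.*

A token of sign $+$ makes $t^3$ the best token of the next level, and a token of sign $-$ makes $t^1$ the best. Level 1 behaves as if it followed a token of sign $+$. All keys of level $j$ lie in $[-13j-11,-13j+1]$, so higher levels have strictly smaller keys.

Lemma 4.1 applies with $\Gamma=8$, and then $e^{-\eta/2}<1-10^{-10}$. To keep high levels from jumping to the front, we replace the vector of each element $x$ of level $j$ by
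$$v_x=b_x+\tfrac14\sum_{i<j}b_{u_i}.$$
This device resembles Kahan's triangular matrix [Kah66]. Multiplying all vectors by 4 makes them integral.

An element of level $j$ is *available* at a position if $u_1,\dots,u_{j-1}$ belong to the prefix. An order is *guarded* if every element is available at its own position.

**Lemma 6.1.** *Let $1-10^{-10}\le\delta\le1$. In a guarded order, the basis $(v_x)$ is size-reduced. The algorithm inserts an element only at a position where it is available, and Corollary 4.2(2) holds for such insertions. In particular, the order stays guarded.*

*Proof.* In a guarded order, the bases $(v_x)$ and $(b_x)$ have the same prefix spans and the same Gram–Schmidt vectors. By Lemma 4.1(1), the coefficients of $(v_x)$ have absolute value at most $1/4+1/40$. If $x$ is available at $S$, then $\pi_Sv_x=\pi_Sb_x$, so Corollary 4.2(2) applies.

Suppose that no element in front of $x$ has an improving insertion. Let $x$ have level $j$ and be unavailable at a prefix $S$. Let $u_i$ be the first guard missing from $S$. By Lemma 4.1(3),
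$$\|\pi_Sv_x\|^2\ge0.98\Bigl(\|b_x\|^2+\tfrac1{16}\sum_{i\le l<j}\|b_{u_l}\|^2\Bigr).$$
By Lemma 4.1(2), every $b_y$ of level $i,\dots,i+20$ has squared norm at least $0.99\|b_{u_i}\|^2$. If $j\le i+20$, we use the term of $x$ and that of $u_i$. Otherwise we use twenty terms of the sum. In both cases
$$\|\pi_Sv_x\|^2>\|b_{u_i}\|^2\ge\|\pi_Sv_{u_i}\|^2.$$
The guard $u_i$ precedes $x$. It either occupies the position in question or has no improving insertion there. So $x$ has none there either. ∎

### 6.2. Lower Bound Proof

Let $\Omega_{h+1}^\pm$ be empty, and put
$$\Omega_j^+=t_j^3,\,u_j,\,\Omega_{j+1}^+,\,t_j^2,\,t_j^1,\qquad
\Omega_j^-=t_j^1,\,u_j,\,\Omega_{j+1}^+,\,t_j^2,\,t_j^3 .$$
The start order is $\Omega_1^-$, which is guarded.

A *$j$-prefix* is a sequence of one token and then the guard for each of the levels $1,\dots,j-1$. Its sign is that of its last token, or $+$ if it is empty. The remaining tokens of these levels are *passengers*. A part of an order is *reduced* if it admits no improving insertion within itself.

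**Lemma 6.2.** *Let a reduced initial part consist of a $j$-prefix $P$ of sign $s$, followed in some order by $u_j$, at least one token of level $j$, all elements of higher levels, and some passengers. Then $P$ is followed by the best token $t$ of level $j$ that is present, by $u_j$, and by $\Omega_{j+1}^{s'}$, where $s'$ is the sign of $t$. If all three tokens are present, $P$ is followed by $\Omega_j^s$.*

*Proof.* Each position holds an element of least key among the remaining available ones. We use downward induction on $j$.

Directly after $P$, the tokens of level $j$ have distinct keys in $[-13j-2,-13j]$. The guard and the passengers have larger keys. So $t$ comes first. It lowers the key of $u_j$ to $-13j-3$, so $u_j$ comes next. By induction, $\Omega_{j+1}^{s'}$ follows.

The remaining tokens of level $j$ then precede the passengers. They are ordered as they were after $P$, because $u_j$ and level $j+1$ lower their keys equally. ∎

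**Lemma 6.3.** *Let the current guarded order begin with a reduced $j$-prefix $P$ of sign $s$, followed by a list $Q$. Suppose that $Q$ is $\Omega_j^{-s}$ interleaved with passengers, none of which has an improving insertion into $P$. Then the algorithm makes at least $2^{h-j}$ insertions before $P,Q$ is reduced.*

*Proof.* By Lemma 6.1 and the hypothesis, $P$ does not change during this time. We take $s=+$; the other case follows by exchanging $t_j^1$ and $t_j^3$. For $j=h$, the token $t_j^2$ has an improving insertion in front of $t_j^1$, which suffices. Let $j<h$.

The algorithm first reduces everything in front of $t_j^2$. By Lemma 6.2, the result is
$$P,\ t_j^1,\ u_j,\ \Omega_{j+1}^+,\ \text{passengers}.$$
It then inserts $t_j^2$ directly after $P$, and $u_j$ directly after $t_j^2$. The order now begins with the reduced $(j+1)$-prefix $P,t_j^2,u_j$ of sign $-$. This is followed by $\Omega_{j+1}^+$ and passengers, now including $t_j^1$. No passenger has an improving insertion into the new prefix. By induction, at least $2^{h-j-1}$ insertions follow.

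When the algorithm reaches $t_j^3$, the part in front of it is $P,t_j^2,u_j,\Omega_{j+1}^-$ followed by passengers. It inserts $t_j^3$ after $P$, and $u_j$ after $t_j^3$. The new prefix has sign $+$, and $t_j^2$ has become a passenger. Induction gives another $2^{h-j-1}$ insertions. ∎

Taking $j=1$ yields the result.

**Theorem 6.4.** *For every $h\ge1$ there is a basis of dimension $n=4h$, with entries of $O(n)$ bits, on which LLL with deep insertions makes at least $2^{h-1}$ insertions for every $\delta\in[1-10^{-10},1]$.*

## 7. Lower Bound for BKZ

BKZ visits every position in each tour and takes the best vector of the block. To postpone a move, we must therefore keep the profitable vector outside the block. Each level of our counter brings its next vector into reach only after the following level has caught up, as in a handshake between asynchronous circuits.

### 7.1. Layout

Fix $\beta\ge10$ and $h\ge2$, and put $L=\beta-9$. Level $j\in\{0,\dots,h\}$ has five *tokens* $t_j^y$ with $y\in\mathbb Z_5$, and a *separator* $p_j$. For $j<h$, it also has a *lane* $g_j^1,\dots,g_j^L$. The tokens of one level form a *type*, and every other element is a type of its own.

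In a *standard order*, one token of each level is its *head*. The other four form its *store*, and the first of these is its *offer*. The order consists of segments $0,\dots,h$ followed by the store of level $h$. Segment $j$ is
$$\text{head of level } j,\quad p_j,\quad \text{store of level } j-1,\quad g_j^1,\dots,g_j^L .$$
Segment 0 has no store, and segment $h$ has no lane.

For $1\le j<h$, the offer of level $j$ lies $L+8=\beta-1$ positions behind its head. So the block of the head contains the offer and no other stored token of that level. For $j=0$ and $j=h$, it contains the whole store.

The key system is 25 times a *coarse* system plus a *fine* system. The coarse system, given in Table 3, maintains the layout.

| Element | Base value | Weights |
|---|---|---|
| $t_j^y$ | $7-3j$; $0$ for $j=0$ | $2$ to $p_j$; $5$ to $p_{j+1}$; $7$ to $g_{j-1}^L$ |
| $p_j$ | $13-3j$; $1$ for $j=0$ | $7$ to $g_{j-1}^L$ and to $g_j^1$ |
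| $g_j^i$ | $4-3j$ | $7$ to $g_j^{i+1}$ |

*Table 3. The coarse system. Weights are symmetric, and all others are zero.*

The fine system does the counting. Define $a:\mathbb Z_5\to\mathbb Z$ by
$$a(0),a(1),a(2),a(3),a(4)=0,1,2,3,1.$$
The fine base values are zero except for $d(t_0^1)=-1$. The fine weights are zero except for
$$w(t_{j-1}^x,t_j^y)=3-a(2x-y),\qquad w(t_j^y,t_j^{y\pm1})=4 .$$
The fine weights of a token sum to 8 within its own level, and to 8 for each adjacent level. So all fine keys lie in $[-24,0]$, and the fine system matters only when coarse keys are equal.

**Fact 7.1.** *The system has $n=(\beta-3)h+6$ elements and satisfies the hypotheses of Lemma 4.1 with $\Gamma=120$. For this value, $e^{-\eta/2}<1-10^{-17}$.*

Indeed, the largest sum of square roots of weights is $5\sqrt{50}+5\sqrt{125}+2\sqrt{175}<120$, attained at a separator. We assume $1-10^{-17}\le\delta\le1$ from now on.

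**Lemma 7.2.** *At every position of a standard order, the occupant has a smaller key than all elements of other types in its block.*

*Proof.* This is trivial in the final store. For a position in segment $j$, the following table lists the coarse keys plus $3j$. The occupant's value is in bold.

| Position | Tokens of level $j$ | $p_j$ | Tokens of level $j-1$ | Next lane element |
|---|---|---|---|---|
| head | **0** | 1 | 1 | 4 |
| separator | 0 | **−1** | 1 | 4 |
| store | −2 | | **−4** | −3 |
| lane | −2 | | | **−3** |

The block extends at most to $p_{j+2}$. Its other elements have value 4 (the rest of lane $j$ and the tokens of level $j+1$), value 1 (lane $j+1$ and the tokens of level $j+2$), or value at least 5 ($p_{j+1}$ and $p_{j+2}$). ∎

### 7.2. Moves

We consider two kinds of moves between standard orders.

- A *rearrangement* moves a token forward within its store, to a position where its key is at most that of the occupant.
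- An *exchange* replaces a head by a token of the same level from its block whose key there is at most that of the head. The old head becomes the offer.

**Lemma 7.3.** *Started in a standard order, BKZ acts as a sequence of rearrangements and exchanges. Each tour makes at most one exchange per level.*

*Proof.* By Corollary 4.2 and Lemma 7.2, a swap or a block insertion in a standard order moves a token to a position of its own type. If this position lies in a store, the step is a rearrangement.

Otherwise, the token becomes the head of its level. This can only happen in step 2 at the head position, so at most once per tour. The old head, which we call the *traveller*, now stands directly behind the new one. Let the *intended order* be the standard order obtained by moving the traveller to the front of its store.

Until the traveller gets there, the two orders agree in front of it. Its right neighbour is the element that occupies its position in the intended order. By Lemma 7.2, swapping these two is improving. So LLL takes this swap or one further left.

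A swap further left cannot move the traveller back. This follows from Lemma 7.2 or, if its left neighbour is the new head, from the choice of a shortest vector. Any other swap further left is a rearrangement of the intended order. Hence the LLL call completes the exchange. ∎

Write the heads as $t_j^{c_j}$, and call $\ell_j=2c_{j-1}-c_j$ the *lag* of level $j\ge1$.

At the head position of level $j\ge1$, the prefix contains one token of level $j-1$ and none of levels $j$ and $j+1$. So the key of $t_j^{c_j+e}$ there is
$$\text{const}+a(\ell_j-e).\tag{b}$$
At the offer position of level $j$, where $1\le j<h$, the prefix contains all tokens of level $j-1$ and just the heads of levels $j$ and $j+1$. So the key of $t_j^{c_j+e}$ there, for $e\ne0$, is
$$\text{const}+a(\ell_{j+1}+2e)-4\cdot\mathbf 1_{e=\pm1}.\tag{c}$$
In (c), the choices $e=\pm1$ always beat $e=\pm2$. The values of $a$ for $e=+1$ and $e=-1$ are $(2,3)$ at lag 0, $(3,1)$ at lag 1, and $(1,0)$ at lag 2. Thus, among these three lags, the next token $t_j^{c_j+1}$ is preferred exactly at lag 0.

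### 7.3. Lower Bound Proof

We start in a standard order with $c_0=1$, and with head $t_j^0$ and offer $t_j^{-1}$ for all $j\ge1$. The head of level 0 is strictly best and never changes.

**Lemma 7.4.** *For $1\le j<h$, let the integer $c_j$ count the exchanges made at level $j$. The following holds after every move.*

1. *The head of level $j$ is $t_j^{c_j}$, and $\ell_j\in\{0,1,2\}$.*
2. *The offer of level $j$ is $t_j^{c_j-1}$ or $t_j^{c_j+1}$.*
3. *If $j\le h-2$ and the offer is $t_j^{c_j+1}$, then $\ell_{j+1}=0$.*

*Proof.* Initially $\ell_1=2$ and all other lags are zero, so the claims hold. Rearrangements preserve them by (c). Exchanges at level $h$ do not affect them.

Consider an exchange at level $j<h$. The new head is the offer. Since $a(\ell+1)>a(\ell)$ for $\ell\in\{0,1,2\}$, formula (b) excludes $t_j^{c_j-1}$. Since $a(-1)>a(0)$, it also excludes $t_j^{c_j+1}$ when $\ell_j=0$. So the new head is $t_j^{c_j+1}$, and $\ell_j$ drops by one from a positive value.

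If $j\le h-2$, then (3) shows that $\ell_{j+1}$ rises from 0 to 2. The new offer is the old head, so (2) and (3) hold at level $j$. If $j\ge2$, level $j-1$ was not offering its next token, because $\ell_j$ was positive. So (3) still holds there as well. ∎

**Theorem 7.5.** *For all $\beta\ge10$ and $h\ge2$ there is a basis of dimension $n=(\beta-3)h+6$, with entries of $O(n)$ bits, on which BKZ with block size $\beta$ performs at least $2^{h-1}$ tours for every $\delta\in[1-10^{-17},1]$.*

*Proof.* When BKZ stops, every occupant has the least key in its block. The block of the last head contains all five tokens of level $h$, so (b) gives $\ell_h\equiv0\pmod5$.

Suppose that $\ell_{j+1}\equiv0$ for some $1\le j<h$. By (c), the offer of level $j$ is $t_j^{c_j+1}$. By (b), this token would beat the head if $\ell_j$ were 1 or 2. Hence $\ell_j=0$.

By downward induction, all lags vanish, and so $c_{h-1}=2^{h-1}$. By Lemma 7.3, these exchanges take place in different tours. ∎

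## 8. Conclusion

The optimal LLL algorithm is not polynomial, and no rule for choosing its swaps can make it so. Deep insertions and BKZ are not polynomial either, even for fixed $\delta<1$ sufficiently close to 1 and, in the case of BKZ, for fixed block size.

These results concern the time to termination. The bases of Sections 5 and 7 are nearly orthogonal from the start, so there is no conflict with the guarantees for early termination in [HPS11, LN25]. On these lattices, one also obtains a reduced basis quickly by always choosing a shortest projected vector next.

Two questions remain. The first is whether the bounds for deep insertions and BKZ extend to every $\delta>1/4$. The second is whether some other method finds an LLL-reduced basis with $\delta=1$ in polynomial time for every lattice.

## References

- [Akh03] A. Akhavi. The optimal LLL algorithm is still polynomial in fixed dimension. *Theoretical Computer Science* 297, 2003.
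- [Fea10] J. Fearnley. Exponential lower bounds for policy iteration. *ICALP*, 2010.
- [FHZ11] O. Friedmann, T. D. Hansen and U. Zwick. Subexponential lower bounds for randomized pivoting rules for the simplex algorithm. *STOC*, 2011.
- [Fri11] O. Friedmann. An exponential lower bound for the latest deterministic strategy iteration algorithms. *Logical Methods in Computer Science* 7(3:19), 2011.
- [FSW14] F. Fontein, M. Schneider and U. Wagner. PotLLL: a polynomial time version of LLL with deep insertions. *Designs, Codes and Cryptography* 73, 2014.
- [GN08] N. Gama and P. Q. Nguyen. Predicting lattice reduction. *EUROCRYPT*, 2008.
- [HPS11] G. Hanrot, X. Pujol and D. Stehlé. Analyzing blockwise lattice algorithms using dynamical systems. *CRYPTO*, 2011.
- [Kah66] W. Kahan. Numerical linear algebra. *Canadian Mathematical Bulletin* 9, 1966.
- [KM72] V. Klee and G. J. Minty. How good is the simplex algorithm? In *Inequalities III*, 1972.
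- [Len01] H. W. Lenstra, Jr. Flags and lattice basis reduction. In *European Congress of Mathematics (Barcelona, 2000)*, 2001.
- [LLL82] A. K. Lenstra, H. W. Lenstra, Jr. and L. Lovász. Factoring polynomials with rational coefficients. *Mathematische Annalen* 261, 1982.
- [LN25] J. Li and P. Q. Nguyen. A complete analysis of the BKZ lattice reduction algorithm. *Journal of Cryptology* 38, 2025.
- [SE94] C. P. Schnorr and M. Euchner. Lattice basis reduction: improved practical algorithms and solving subset sum problems. *Mathematical Programming* 66, 1994.
- [ZY26] H. Zhong and Y. Ye. Policy iteration is not polynomial for deterministic Markov decision processes: the price of algorithmic anarchy. arXiv:2609.40147, 2026.
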